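\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\cA}{{\mathcal A}}

\begin{document}

\title{Unknotting nearby Lagrangian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

This paper is about exact Lagrangian submanifolds of $T^*\Sigma$, where $\Sigma$ is a closed orientable surface of genus at least two. Arnold's nearby Lagrangian conjecture \cite{arn} predicts that a closed exact Lagrangian $L\subset T^*\Sigma$ is Hamiltonian isotopic to the zero section. The conjecture has two halves. One concerns the components of the symplectomorphism group of $T^*\Sigma$. The other is a knot problem, which asks whether the complement of $L$ can differ from that of the zero section.

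\bigskip

\noindent\textit{Is every closed exact Lagrangian in $T^*\Sigma$ the image of the zero section under a compactly supported symplectomorphism?}

\bigskip

For the sphere and the torus, one answers this by compactifying the cotangent bundle to a rational surface and using its rulings. That is impossible in higher genus, because a Lagrangian of positive self-intersection does not fit in a closed symplectic manifold with $b_2^+=1$. Here we answer the question by working with holomorphic curves over very long closed geodesics.

\subsection{Results}

Our main result is the following.

\begin{theorem}\label{one}
Let $\Sigma$ be a closed orientable surface of genus at least two, and let $L\subset T^*\Sigma$ be a closed connected exact Lagrangian. There is a compactly supported symplectomorphism of $T^*\Sigma$ which maps the zero section onto $L$.
\end{theorem}

In particular, $T^*\Sigma\smallsetminus L$ is symplectomorphic to the symplectization of the unit cotangent bundle, and $L$ is the skeleton of a Weinstein structure which is standard at infinity. The second result says that the conclusion of Arnold's conjecture holds in a finite cover.

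\begin{theorem}\label{two}
For $\Sigma$ and $L$ as above, there is a finite cover $\Sigma'\to\Sigma$ such that the preimage of $L$ in $T^*\Sigma'$ is Hamiltonian isotopic to the zero section.
\end{theorem}

We do not prove that $L$ is Hamiltonian isotopic to the zero section in $T^*\Sigma$ itself. See Question \ref{conn}.

\subsection{Overview}

The strategy is taken from the work of Hind and Kerman on Lagrangian tori in $S^2\times S^2$ \cite{hk}. They stretch the neck along an unknown Lagrangian and show that curves of very large degree are forced into a special position. They then inflate along these curves, to reach a new copy of the ambient manifold in which the Lagrangian can be recognized.

For us, length plays the role of degree. Each primitive closed geodesic of a hyperbolic metric on $\Sigma$ is the asymptotic limit of a holomorphic half-cylinder with boundary on $L$. After a finite amount of stretching, these half-cylinders satisfy estimates which do not depend on the geodesic (Proposition \ref{ends}), and those over disjoint simple geodesics are embedded and disjoint (Lemma \ref{disjoint}). For a suitable sequence of pairs of simple geodesics, the half-cylinders come arbitrarily close to one another along two paths running from $L$ to infinity (Proposition \ref{special}). There we join them by Lagrangian ribbons (Proposition \ref{complex}). After inflation along the cylinders, a neighborhood of this configuration contains an entire cotangent fiber of $L$. A second use of the same curves then confines whatever is still nonstandard to the cotangent bundle of an open surface, placed away from $L$, where it is removed by the methods of Gromov and McDuff.

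Theorem \ref{two} follows from Theorem \ref{one}, from the second part of its proof, and from the uniqueness of Lagrangian planes in $\RR^4$ due to Eliashberg and Polterovich \cite{ep}.

\subsection{Commentary and further questions}

The nearby Lagrangian conjecture was proved for $S^2$ and $\RR P^2$ by Hind \cite{hi}, for the torus by Dimitroglou Rizell, Goodman and Ivrii \cite{rgi}, and recently for the Klein bottle by Gao, Wu and Yuan \cite{gwy}. A counterexample in high dimensions is announced in \cite{oai}. The division into two halves is the one followed, for Lagrangian pinwheels, by Adaloglou, Bargall\'o i G\'omez and Hauber in \cite{abh}.

In higher genus, it is known from work of Fukaya, Seidel and Smith \cite{fss}, Abouzaid \cite{ab} and Kragh \cite{kr} that $L$ cannot be told from the zero section by its homotopy type or by Floer theory. We rely on these results. A preprint of Hind and Ivrii \cite{hiv}, which we do not use, states that $L$ is smoothly isotopic to the zero section. C\^ot\'e and Dimitroglou Rizell \cite{cdr} prove the uniqueness of cotangent fibers over open surfaces of any genus, and the zero sections of some planar surfaces are treated in \cite{ep,dr,wa}. To our knowledge, Theorem \ref{one} is the first determination of the symplectomorphism type of the pair $(T^*\Sigma,L)$ for an arbitrary exact $L$ when $\Sigma$ has genus at least two.

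Two further borrowed ideas should be mentioned. Inflation is due to Lalonde and McDuff \cite{lm}. The ordering argument in Proposition \ref{special} is modeled on Morse's study of minimal geodesics on surfaces of higher genus \cite{mo}.

By Theorem \ref{one}, a positive answer to the next question would complete the proof of Arnold's conjecture for $\Sigma$.

\begin{question}\label{conn}
Is the group of compactly supported symplectomorphisms of $T^*\Sigma$ connected?
\end{question}

\section{Conventions, notation and quoted results}

Surfaces are identified with their zero sections. We write $\lambda=p\,dq$ and $\omega=d\lambda$. Given a hyperbolic metric on $\Sigma$, let $Y$ be the unit cotangent bundle, so that $T^*\Sigma\smallsetminus\Sigma=\RR\times Y$ with $\lambda=e^s\alpha$. The \emph{cone} over $\Lambda\subset Y$ is $\RR\times\Lambda$. An oriented immersed curve $\gamma$ has a unit tangent lift $\dot\gamma\subset Y$, which is transverse to $\ker\alpha$, and $\bar\gamma$ denotes $\gamma$ with its orientation reversed. For a geodesic $g$, let $P_g$ be the closure of the cone over $\dot g$, and set $T^*g=P_g\cup P_{\bar g}$. A tilde denotes a preimage in the universal cover.

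We use the following results.

\begin{itemize}
\item[(R1)] If $L\subset T^*\Sigma$ is closed, connected and exact, then $L\to\Sigma$ is a homotopy equivalence, the Maslov class of $L$ vanishes, and $L$ is isomorphic to $\Sigma$ in the Fukaya category over $\FF_2$ \cite{fss,ab,kr}.
\item[(R2)] The closed-open maps $SH^*(T^*\Sigma;\FF_2)\to H^*(L;\FF_2)$ commute with isomorphisms in the Fukaya category \cite{rs}. Viterbo's isomorphism identifies the map for $L=\Sigma$ with evaluation of loops at their base point, followed by Poincar\'e duality \cite{ab2}.
\item[(R3)] A sequence of proper $J$-holomorphic curves in a four-manifold, with locally bounded area, has a subsequence converging as currents, and locally in the Hausdorff sense, to a $J$-holomorphic curve with positive integer multiplicities \cite{ta}. Near a smooth point of multiplicity one, the curves are graphs which converge smoothly \cite{al}.
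\item[(R4)] If a cover of a closed surface has finitely generated fundamental group, then each of its compact subsets embeds in an intermediate finite cover \cite{sc}.
\item[(R5)] A Lagrangian plane in $T^*\RR^2$ which agrees with a fiber outside a compact set is carried to that fiber by a compactly supported Hamiltonian isotopy \cite{ep}.
\end{itemize}

By (R1), a Lagrangian isotopy between closed exact Lagrangians in $T^*\Sigma$ can be made exact by translating along closed one-forms. So two such Lagrangians are Hamiltonian isotopic as soon as they are Lagrangian isotopic.

\section{Proof of Theorem \ref{one}.}

Let $S$ be either $\Sigma$ or the complement of a closed disk in $\Sigma$. Let $L\subset T^*S$ be a Lagrangian which agrees with $S$ outside a compact set and projects to $S$ by a homotopy equivalence.

\begin{definition}
Let $Z\subset T^*S\smallsetminus S$ be a compact domain with smooth boundary. We say that $L$ is \emph{standard off $Z$} if there is a symplectic embedding $\Psi$ of a neighborhood of the closure of $T^*S\smallsetminus Z$ into $T^*S$, which is the identity outside a compact set and maps $S$ onto $L$.
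\end{definition}

Thus $(T^*S,L)$ is obtained from $(T^*S,S)$ by replacing $Z$ with an unknown compact piece, namely $T^*S\smallsetminus\Psi(T^*S\smallsetminus Z)$. We begin with two ways of simplifying this situation.

\subsection{Reduction 1. We may move $Z$.}

\begin{lemma}\label{move}
Suppose that $L$ is standard off $Z$. Let $\psi_t$ be an isotopy of embeddings of a neighborhood of $Z$ into $T^*S\smallsetminus S$, starting at the inclusion, such that each $\psi_t^*\omega$ is a constant multiple of $\omega$. Then $L$ is Lagrangian isotopic, with compact support, to a Lagrangian which is standard off $\psi_1(Z)$. The unknown piece is unchanged up to scale.
\end{lemma}

\begin{proof}
Replace $\psi_t(Z)$ by the rescaled unknown piece. Isotopy extension identifies the resulting manifolds with $T^*S$. We obtain symplectic forms $\omega_t$, equal to $\omega$ outside a compact set, for all of which $L$ is Lagrangian. The class of $\omega_t-\omega$ in $H^2_c(T^*S;\RR)$ vanishes. Indeed, this group is zero if $S$ is open, and it injects into $H^2(L;\RR)$ if $S=\Sigma$, since $\chi(\Sigma)\neq0$. Moser's argument gives a compactly supported isotopy $\phi_t$ with $\phi_t^*\omega_t=\omega$. The required Lagrangian isotopy is $\phi_t^{-1}(L)$.
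\end{proof}

\begin{example}[Inflation]\label{inflate}
Let $\gamma$ be a properly embedded geodesic with $Z\cap T^*\gamma=\emptyset$. Choose collar coordinates $(q_1,q_2)$ in which $\gamma=\{q_2=0\}$ and $\partial_{q_2}$ is orthogonal to $\gamma$. Then $T^*\gamma=\{q_2=p_2=0\}$, so for small $\delta$ the function $p_2$ has no zeros on the part of $Z$ over $\{|q_2|\le\delta\}$. Let $\chi\geq0$ be supported in $(-\delta,\delta)$ and equal to $1$ on $[-\delta/2,\delta/2]$. The maps
$$p\mapsto p+t\,\mathrm{sign}(p_2)\,\chi(q_2)\,dq_2,\qquad t\geq0,$$
are symplectic near $Z$ and keep it off the zero section. They preserve $q$, $p_1$ and the sign of $p_2$, and they make $|p_2|$ as large as we wish over $\{|q_2|\le\delta/2\}$. This is inflation along $T^*\gamma$, as seen from its complement.
\end{example}

\subsection{Reduction 2. We may erase the unknown piece over an open surface.}

The next lemma is a variant of results of Gromov \cite{gr} and McDuff \cite{mc}.

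\begin{lemma}\label{erase}
Let $U$ be a connected, orientable, noncompact surface of finite type.
\begin{enumerate}
\item If an exact symplectic manifold $M$ is obtained from $T^*U$ by replacing a compact domain, then there is a symplectomorphism $M\to T^*U$ which is the identity outside a compact set.
\item The group of compactly supported symplectomorphisms of $T^*U$ is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
The Weinstein manifold $T^*U$ has only handles of index $0$ and $1$. It is therefore symplectomorphic to $(V\times\CC,\omega_0)$, where $V$ is a complete planar Weinstein surface and $\omega_0$ is split \cite{ce}. Choose a compact $V_0\times D_0$ whose interior contains the replaced domain, and embed each factor in a sphere. Making the same replacement in $S^2\times S^2$ gives a closed manifold $\overline M$.

Take a tame $J$ on $\overline M$ which is split outside a compact part of the interior of the modified $V_0\times D_0$. A reducible curve in the class of $\{pt\}\times S^2$ would have a component disjoint from all the standard horizontal and vertical spheres. It would lie in $M$, contradicting exactness. By \cite{gr,mc}, the spheres in this class are the fibers of a fibration over $S^2\times\{\infty\}$. Near this section the fibers are graphs of holomorphic maps from the second factor to the first. Precomposing these maps with a radial map which collapses a small disk, we make the fibers vertical near the section and keep them symplectic.

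The group of compactly supported diffeomorphisms of $\RR^2$ is contractible, so the fibration can be trivialized relative to the region where it is standard. This yields a diffeomorphism $\Theta\colon M\to V\times\CC$, equal to the identity outside a compact set, such that $\omega_1=\Theta_*\omega$ is positive on each $\{pt\}\times\CC$.

Let $\zeta\geq0$ be a compactly supported two-form on $V$ which is positive on $V_0$. The forms $(1-t)\omega_0+t\omega_1+N\zeta$ are symplectic for all $N\geq0$ if $t\in\{0,1\}$, and for all $t\in[0,1]$ if $N$ is large. Pull them back by $f_N\times\mathrm{id}$, where $f_N$ is an isotopy of $V$ with $f_N^*(\omega_V+N\zeta)=\omega_V$. We get a path of symplectic forms from $\omega_1$ to $\omega_0$ which is constant outside a compact set. As $H^2_c(V\times\CC)=0$, Moser's argument proves (1).

For (2), let $\phi$ be compactly supported, and carry out the construction for a path of almost complex structures from a split $J_0$ to $\phi^*J_0$. The choices form contractible spaces, so we may take $\Theta$ to run from the identity to $\phi$. At both ends the path of forms is constant. The outcome is a path of compactly supported symplectomorphisms from the identity to $\phi$.
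\end{proof}

\subsection{A route to Theorem \ref{one}.}

We will prove the following two statements about a closed connected exact Lagrangian $L\subset T^*\Sigma$.

\begin{proposition}\label{A}
There are a compactly supported symplectomorphism $\phi$, and an exact Lagrangian $L_1$ which coincides with the zero section over some disk, such that $L$ is Lagrangian isotopic to $\phi(L_1)$.
\end{proposition}

\begin{proposition}\label{B}
If $L$ meets some cotangent fiber transversally in exactly one point, then $L$ is Hamiltonian isotopic to the zero section.
\end{proposition}

Together they show that $L$ is Lagrangian isotopic to $\phi(\Sigma)$, which is exact because $H^1_c(T^*\Sigma)=0$. Hence $L$ is Hamiltonian isotopic to $\phi(\Sigma)$, and Theorem \ref{one} follows. Both propositions rest on the holomorphic curves studied in the next three subsections.

\subsection{The stretching scenario.}\label{stretch}

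Write $X=T^*\Sigma$. Fix a Weinstein embedding $\Psi_0$ of $\{|p|\le r_0\}$ onto a neighborhood of $L$, whose restriction to $\Sigma$ is homotopy inverse to the projection. Choose $R_0$ so that its image lies in $\{|p|<R_0\}$. We call this image the \emph{bottom} of $X$, the set $\{|p|\geq R_0\}$ the \emph{top}, and the rest the \emph{middle}. In the bottom we always use the coordinates given by $\Psi_0$. Since $L$ is exact, $\omega$ has a primitive $\lambda'$ which equals $p\,dq$ in both the bottom and the top. Fix also a map $\pi\colon X\to\Sigma$, homotopic to the projection, which equals $(q,p)\mapsto q$ in both regions.

For $T>1$, choose a \emph{height} $\sigma\colon X\to[0,\infty)$ for which the bottom is $\{\sigma\le T\}$ and the top is $\{\sigma\geq T+1\}$. In these regions $|p|$ is to be a function of $\sigma$ with positive derivative. It is proportional to $\sigma$ near $0$, and to $e^\sigma$ near $T$ and in the top. Fix a function $w(\sigma)$, with values in $(0,1]$ for $\sigma>0$, which equals $\sigma$ near $0$ and equals $1$ for $\sigma\geq1$.

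Let $\alpha,\beta_1,\beta_2$ be the usual coframe on $Y$, where $\beta_2$ is the connection form and $d\alpha=\beta_2\wedge\beta_1$. The \emph{model} almost Hermitian structure is the one for which
$$d\sigma+i\alpha,\qquad w\beta_2+i\beta_1$$
is a unitary coframe. It is compatible with $\omega$ and smooth along the zero section. The involution $p\mapsto-p$ is antiholomorphic, and the surfaces $T^*g$ are holomorphic. Equip $X$ with the model structure in the bottom and top, and with a fixed extension to the middle whose almost complex structure $J$ is compatible with $\omega$. Increasing $T$ stretches the neck around $L$, and the geometry is bounded uniformly in $T$. In the bottom, a curve with boundary on $L$ can be \emph{doubled} by the involution.

\begin{lemma}\label{exist}
For every primitive oriented closed geodesic $K$, there is a $J$-holomorphic half-cylinder with boundary on $L$ which is asymptotic to $\dot K$.
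\end{lemma}

\begin{proof}
Half-cylinders project from finite covers. So by (R4), and a further double cover if needed, we may assume that $K$ is simple and nonseparating. The circle of parametrizations of $K$ defines a class in $SH^1(X;\FF_2)$, supported in the free homotopy class of $K$. By (R2) its image in $H^1(\Sigma;\FF_2)$ is dual to $[K]\neq0$. By (R1) and (R2) its image in $H^1(L;\FF_2)$ is also nonzero. Hence, for any Floer data of slope greater than the length of $K$, there is a Floer half-cylinder in this free homotopy class with boundary on $L$.

Take Hamiltonians of a fixed slope which vanish on $\{\sigma\le n\}$, use $J$ there, and let $n\to\infty$. This is the neck stretching of \cite{bo}, and the Hofer energies are bounded in terms of the slope. By \cite{behwz} and exactness, the component of the limit which contains the boundary is a punctured $J$-holomorphic disk of finite energy. The original domains are annuli, so one puncture is homotopic to $K$ and any others are contractible in $X$. No closed geodesic is contractible, and $K$ is the only one in its homotopy class. The lemma follows.
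\end{proof}

A lift $C\subset\widetilde X$ of such a half-cylinder is a holomorphic half-plane, asymptotic to a lift $g\subset\HH^2$ of $K$. We call it a \emph{sheet over $g$}.

\subsection{Estimates which do not depend on the geodesic.}\label{estimates}

Let $C$ be a sheet over $g$. Let $(\tau,r)$ be Fermi coordinates along $g$, so that the metric is $dr^2+\cosh^2r\,d\tau^2$, and pull them back to $\widetilde X$ by $\pi$. The origin of $\tau$ is arbitrary. For a small $\kappa>0$ put $\rho=e^{-\kappa|\tau|}$. For heights $t$ in the bottom or the top, define the \emph{weighted action}
$$\cA(t)=\int_{C\cap\{\sigma=t\}}\rho\,\alpha .$$
The integrand is nonnegative. The form $\rho\,d\tau$ is closed, so its integral over each level of $C$ is $\cA_0=2/\kappa$. Also $\cA(t)\to\cA_0$ as $t\to\infty$.

In the model regions, let $\theta$ be the angle from $\partial_\tau$ to $p$, and put
$$h=\sin\theta\tanh r,\qquad f=\cos^2\theta\tanh^2r+\frac{\sin^2\theta}{\cosh^2r}.$$
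On $\widetilde Y$, the function $f$ vanishes only along $\dot g$ and $\dot{\bar g}$. We identify two-forms on $C$ with functions, using the area form. Define $A,B\geq0$ and $E$ by
$$A^2=d\sigma\wedge\alpha,\qquad B^2=w\,d\alpha,\qquad E=B^2/w+wfA^2 .$$
Then $A^2+B^2=1$ and $E\geq2\sqrt f\,AB$.

\begin{lemma}\label{action}
For $\kappa$ small enough, the following hold, with constants independent of $T$ and $C$.
\begin{enumerate}
\item If $[t_1,t_2]$ is an interval of heights in the bottom or in the top, then $\cA(t_2)-\cA(t_1)\geq\frac1{20}\int_{C\cap\{t_1\le\sigma\le t_2\}}\rho E$.
\item The function $\cA$, the integral of $\rho E$ over the bottom and top, and the area of $C$ in any box $\{|\tau-\tau_0|\le1,\ |\sigma-t|\le1\}$ are bounded.
\item In the bottom, $\cA\geq\cA_0$. In the top, $\cA\le\cA_0$, and $\cA_0-\cA(T+t)$ decays exponentially in $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
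We have $d\tau=c_1\alpha+c_2\beta_1$ with $c_1=\cos\theta/\cosh r$ and $c_2=-\sin\theta/\cosh r$. From $d\theta=\beta_2+\sinh r\,d\tau$ we get $dh=f\alpha+h_1\beta_1+h_2\beta_2$, where
$$h_1=\sin\theta\cos\theta\,(\cosh^{-2}r-\tanh^2r),\qquad h_2=\cos\theta\tanh r .$$
Thus $|c_2|,|h_2|\le\sqrt f$, $|h_1|\le2\sqrt f$ and $|hc_1|\le f/2$. Set
$$\mu=5\alpha-wh\,d\sigma .$$
On $C$ these bounds give
$$d\mu\geq\frac{5B^2}{w}+wfA^2-3\sqrt f\,AB\geq\frac E2,\qquad |d\tau\wedge\mu|\le4E .$$
So $d(\rho\mu)\geq\rho E/4$ when $\kappa\le1/16$, and (1) is Stokes' theorem. The integrals converge because $C$ is periodic.

In the middle, $\lambda'$ and $d\tau$ are bounded, so $d(\rho\lambda')\geq\rho\,\omega/2$ on $C$ for small $\kappa$. Hence
\begin{equation}\label{mid}
R_0\,\cA(T+1)-r_0\,\cA(T)\geq\frac12\int_{C\cap\{T\le\sigma\le T+1\}}\rho\,\omega .
\end{equation}
By (1) we have $\cA\le\cA_0$ in the top. Then (2) follows from (1) and \eqref{mid}, because $\int\rho A^2=\int\cA(t)\,dt$ and $B^2\le E$.

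Since $c_2^2\le2(1-c_1)$, we have $d\sigma\wedge(\alpha-d\tau)\geq(1-c_1)A^2-|c_2|AB\geq-B^2/2$. Therefore
$$\frac1\delta\int_t^{t+\delta}\cA\ \geq\ \cA_0-\frac1{2\delta}\int_{C\cap\{t\le\sigma\le t+\delta\}}\rho B^2 .$$
For $t=0$ and small $\delta$ we have $B^2\le\delta E$, so the last term tends to zero with $\delta$. With (1), this gives $\cA\geq\cA_0$ in the bottom. In the top, $\delta=1$ gives $\cA_0-\cA(t+1)\le10(\cA(t+1)-\cA(t))$, which implies exponential decay.
\end{proof}

\begin{lemma}\label{limit}
Let $C_k$ be sheets over $g$, for any values of $T$. Suppose that, for some heights $t_k$ and some $N_k\to\infty$, the part of $C_k$ in $\{|\tau|\le N_k,\ |\sigma-t_k|\le N_k\}$ lies in a model region, and that the integral of $\rho E$ over it tends to zero. Then a subsequence converges to $mP_g+(m-1)P_{\bar g}$ for some $m\geq1$. Here, if $t_k\to\infty$, we translate $\sigma$ by $t_k$ and take the limit in $\RR\times\widetilde Y$. No points with $\tau$ and $\sigma-t_k$ bounded escape to $|r|=\infty$, and the mean of $\cA$ on $[t_k,t_k+1]$ tends to $(2m-1)\cA_0$. If $m=1$, the $C_k$ converge smoothly as graphs.
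\end{lemma}

\begin{proof}
Apply (R3), to the doubles if $t_k$ is bounded. On the limit $B=0$ and $f=0$, so it is a combination of $P_g$ and $P_{\bar g}$.

Suppose that points $z_k\in C_k$ escape, and recenter at them by isometries. The new limit is nonempty by the monotonicity lemma, and it has $B=0$. So it contains the cone over a complete orbit of the geodesic flow, and has infinite area in a bounded range of heights. But $|d\tau|=1/\cosh r$, so $\tau$ is almost constant on larger and larger balls about $z_k$. This contradicts the area bound for boxes.

The integral of $\rho\,d\sigma\wedge d\tau$ now shows that the two multiplicities differ by one. The integral of $\rho\,d\sigma\wedge\alpha$ gives the limit of the mean of $\cA$. The last assertion is part of (R3).
\end{proof}

\begin{proposition}\label{ends}
For every $\epsilon>0$ there is a $t_0$ such that the following holds for all sufficiently large $T$. The parts of any sheet over $g$ in $\{\sigma\le1\}$ and in $\{\sigma\geq T+t_0\}$ are graphs over $P_g$ of normal fields with $C^3$-norm less than $\epsilon$. In the top, the norm tends to zero as $\sigma\to\infty$, uniformly in the sheet. For fixed $T$, the function $|r|$ is bounded on sheets, uniformly in the sheet.
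\end{proposition}

\begin{proof}
The statements about the top follow from Lemmas \ref{action} and \ref{limit}. For the bottom, consider sheets $C_k$ with $T_k\to\infty$, and any choice of origins for $\tau$. By Lemma \ref{action}(2), there are heights $t_k\in[T_k/4,T_k/2]$ to which Lemma \ref{limit} applies.

\medskip
\noindent{\bf Claim.} At these heights, $m=1$.
\medskip

Suppose that $m\geq2$, and fix a large $N$. By the coarea formula there is a regular height $t\in[t_k,t_k+1]$ at which the level of $C_k$ has length bounded independently of $k$ in $\{|\tau|\le3N\}$. Both multiplicities in the limit are nonzero. So this level contains disjoint arcs $\gamma_+$ and $\gamma_-$ from $\tau=-3N$ to $\tau=3N$, which approach $\dot g$ and $\dot{\bar g}$ as $k\to\infty$. The level $T_k+t_0$ is a third such arc, $\gamma_0$.

Divide $\{|\tau|<3N\}$ into three slabs of width $2N$. In each slab, consider the components of the part of the domain of $C_k$ which lies strictly between the two levels. If every slab had a component adjacent to all three arcs, the domain would contain the graph $K_{3,3}$. But the domain is a half-plane. So some slab, say $\{|\tau-\tau_0|<N\}$, contains a component $Q$ which is adjacent to a subarc of $\gamma_+$ or $\gamma_-$ crossing the slab, and is not adjacent to $\gamma_0$.

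Repeat the proofs of Lemma \ref{action}(1) and of \eqref{mid} on $Q$, with the weight $\rho_N=e^{-\kappa|\tau-\tau_0|}-e^{-\kappa N}$. This weight vanishes on the sides of the slab. By Lemma \ref{action}(2), the change of weight introduces errors of size $O(Ne^{-\kappa N})$. Since $Q$ has no upper boundary,
$$\int_{\partial Q\cap\{\sigma=t\}}\rho_N\,\alpha=O(Ne^{-\kappa N}).$$
The subarc alone contributes at least $\int\rho_N\,d\tau-o(1)$ to the left side, and this is close to $2/\kappa$. The contradiction proves the Claim.

\medskip

We now have $\cA_0\le\cA\le\cA_0+o(1)$ at all heights below $t_k$. Hence Lemma \ref{limit} applies at height zero, with $m=1$. This proves the statement about $\{\sigma\le1\}$.

Finally, suppose that $|r|$ is large at a point of a sheet. The sheet is connected, so it contains a path from this point to one of the two graphs. Along a long initial part of the path, $\tau$ is almost constant and the height is at most $T+t_0$. The monotonicity lemma contradicts the area bound for boxes.
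\end{proof}

From now on $\epsilon$ is small, in a way that depends only on the hyperbolic surface, and $T$ is fixed. In particular, a sheet $C$ over $g$ meets $\widetilde L$ only along $\partial C$, which is a small graph over $g$.

\subsection{Intersections of sheets.}\label{count}

We compute intersection numbers by comparison with the zero section, as follows.

\begin{itemize}
\item[$(*)$] Let $\Pi,\Pi'$ be proper piecewise smooth surfaces in $\widetilde X$. Suppose that at large heights they agree with two disjoint surfaces $\Pi_0,\Pi_0'$ having the same domains, and that elsewhere they are at bounded distance from them. Join them to $\Pi_0,\Pi_0'$ by the homotopy which is geodesic in $\HH^2$ and linear in the fibers. If the intersections stay in a compact set, then $\Pi\bullet\Pi'=0$. The same holds equivariantly, in the quotient of $\widetilde X$ by a deck transformation.
\end{itemize}

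Two disjoint geodesics which come within $2\epsilon$ of each other are almost parallel there. We call disjoint oriented geodesics \emph{coherent} unless they come this close while running in opposite directions.

\begin{lemma}\label{disjoint}
Let $C$ and $C'$ be sheets over $g$ and $g'$.
\begin{enumerate}
\item The sheet $C$ is embedded.
\item If $g$ and $g'$ are disjoint, or if $g'=\bar g$, then $C\cap C'\subset\widetilde L$.
\item If $g$ and $g'$ are disjoint and coherent, then $C\cap C'=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut off the graphs of Proposition \ref{ends}, inside $\{\sigma<1\}$ and at a very large height. This gives a symplectic surface $C_\flat$ which equals $P_g$ near $\widetilde L$ and near infinity, and whose interior misses $\widetilde L$.

Suppose that $g$ and $g'$ are disjoint. As lifts of closed geodesics, they have no common endpoint. Attach to $C_\flat$ and $C'_\flat$ the disjoint half-planes in $\widetilde L$ bounded by $g$ and $g'$. This creates no intersections, so $(*)$ gives $C_\flat\bullet C'_\flat=0$.

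If the geodesics are not coherent, then near $\widetilde L$ their sheets consist of covectors pointing in opposite directions. The cut-off does not affect the interior intersections, and positivity shows that there are none. If they are coherent, consider the doubles of the two graphs in $\{\sigma\le1\}$. Their intersection number is not changed by the cut-off, and neither graph meets the mirror image of the other off $\widetilde L$. Therefore
$$2\,\#\{\text{interior intersections}\}+\#\{\text{boundary intersections}\}=2\,C_\flat\bullet C'_\flat=0,$$
where all points are counted with positive multiplicity. This proves (3) and the first case of (2).

For the remaining statements, divide by the stabilizer of $g$. If $g'=\bar g$, shift $C_\flat$ and $C'_\flat$ near $\widetilde L$ to opposite sides of $g$, and argue as in the noncoherent case.

For (1), let $\nu$ be a horizontal unit vector field normal to $g$, defined along both ends of $C_\flat$. Push $C_\flat$ off itself along any extension of $\nu$, and attach opposite halves of $\widetilde L$ to the two copies. By $(*)$ their intersection number is zero. By adjunction, it is also twice the number of singularities, counted positively, plus the first Chern number of $TX$ relative to the horizontal frames at the two ends. This Chern number is half the Maslov class of $L$ on the boundary curve, up to sign, and it vanishes by (R1).
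\end{proof}

If $g_n\to g$, then by (R3) any sheets over the $g_n$ have a convergent subsequence. We call the limit a \emph{leaf over $g$}. It satisfies the conclusions of Proposition \ref{ends}.

\begin{lemma}\label{leaf}
A leaf is irreducible, has multiplicity one, and is determined by its oriented boundary curve. Suppose that two leaves, over different oriented geodesics, are limits of pairs of sheets as in Lemma \ref{disjoint}(2). Then they are disjoint off $\widetilde L$, and their boundary curves can meet only where they run in almost opposite directions.
\end{lemma}

\begin{proof}
The component which contains the graph in the top has multiplicity one. The other components have bounded height, so their weighted action vanishes at large heights. By Lemma \ref{action}(1) and \eqref{mid}, which apply to any union of components, they have zero area. The second assertion is unique continuation for the doubles. The last one follows from Lemma \ref{disjoint}, since an isolated intersection of two leaves, or of their doubles, would persist in the approximating sheets.
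\end{proof}

\subsection{The existence of special half-cylinders.}

We do not know that the leaf over a given geodesic is unique. The next result uses the freedom to vary the geodesic to get around this.

\begin{proposition}\label{special}
There are disjoint oriented simple closed geodesics $K_n,K_n'$, with $K_n'$ bounding a one-holed torus which contains $K_n$, and half-cylinders over $K_n,\bar K_n,K_n',\bar K_n'$, with the following properties.
\begin{enumerate}
\item A lift of $K_n$ and a lift of $K_n'$ converge to a geodesic $g_1$. A lift of $\bar K_n$ and a lift of $K_n'$ converge to a geodesic $g_2$.
\item All other lifts of the four oriented geodesics stay outside fixed neighborhoods of $g_1$ and $g_2$ in the space of oriented geodesics. The lengths of the $K_n$ tend to infinity.
\item For $i=1,2$, the two sheets whose geodesics converge to $g_i$ converge to the same leaf $C_i$.
\end{enumerate}
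\end{proposition}

\begin{proof}
Let $\gamma$ be a geodesic dividing $\Sigma$ into a one-holed torus $\Sigma_1$ and a surface $\Sigma_2$. With a base point on $\gamma$, choose simple generators $a,b$ of $\pi_1(\Sigma_1)$ such that $\gamma$ represents $k=a^{-1}b^{-1}ab$. Let $c$ be a nonseparating simple loop in $\Sigma_2$, oriented so that $ac$ is simple. The closed curve $b$ crosses $ac$ once, at the start of $a$. So the boundary of a regular neighborhood of their union is $(ac)^{-1}b^{-1}(ac)b$.

We apply mapping classes of $\Sigma_1$ and $\Sigma_2$ to these two curves. In $\Sigma_2$, twist $n$ times along a simple curve which crosses $c$ once. This turns $c$ into $z_n=cd^n$, where $d$ represents the twisting curve. In $\Sigma_1$, start from $(x_0,y_0)=(a,b)$ and apply an infinite sequence of the moves
$$(x,y)\mapsto(x,xy),\qquad(x,y)\mapsto(yx,y),$$
beginning with the first and using each infinitely often. The moves preserve $k$ and are induced by Dehn twists. With $y_n'=x_n^{-1}y_nx_n=y_nk^{-1}$, we obtain
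$$K_n=z_nx_n,\qquad K_n'=z_ny_nz_n^{-1}(y_n')^{-1}.$$

The $(x_n,y_n)$ are the standard pairs in the theory of Sturmian words \cite[Chapter 2]{lo}. The words $x_n,y_n,y_n'$ are positive, $x_ny_n$ and $y_nx_n=x_ny_n'$ differ only in their last two letters, and $x_n$ is a suffix of $x_{n+1}$. It follows that $x_n,y_n,y_n'$ converge to one infinite positive word $\eta_+$, and that $x_n^{-1},(y_n')^{-1}$ converge to one infinite negative word $\eta_-$. Each of $\eta_\pm$ determines the sequence of moves, through the continued fraction of its letter frequency. We view $\eta_\pm$ as points of $\partial\HH^2$.

Let $\gamma_0\subset\HH^2$ be the axis of $k$. The geodesics $z_n^{\pm1}\gamma_0$ cut off disjoint arcs $J_n^\pm\subset\partial\HH^2$. These converge, from one side, to points $\xi_\pm$. Neither the arcs nor their limits depend on the moves.

The four oriented geodesics cross from $\Sigma_2$ to $\Sigma_1$ six times in all. A crossing corresponds to a subword $z_n^{\pm1}v$ with $v\in\pi_1(\Sigma_1)$. It has a lift which starts in $J_n^\mp$ and ends in the arc cut off by $v\gamma_0$. The limiting endpoints are as follows.

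\medskip
\begin{center}
\begin{tabular}{|l|l|}
\hline
$K_n$ & $(\xi_-,\eta_+)$\\ \hline
$\bar K_n$ & $(\xi_+,\eta_-)$\\ \hline
$K_n'$ & $(\xi_-,\eta_+)$ and $(\xi_+,\eta_-)$\\ \hline
$\bar K_n'$ & $(\xi_-,k^{-1}\eta_-)$ and $(\xi_+,\eta_+)$\\ \hline
\end{tabular}
\end{center}
\medskip

\noindent The points $\eta_\pm$ lie in different orbits of $k$, because their tails have opposite signs. So do the points $\xi_\pm$, because $d$ is not conjugate to its inverse. Put $g_1=(\xi_-,\eta_+)$ and $g_2=(\xi_+,\eta_-)$. Any lift close to $g_1$ or $g_2$ crosses $\gamma_0$, and so is one of the six, up to a power of $k$. This proves (1) and (2).

For each sequence of moves, choose half-cylinders by Lemma \ref{exist}, and pass to a subsequence along which the four sheets in (3) converge. If the two leaves over $g_1$ are different, then their boundaries are different graphs over $g_1$. These enclose a nonempty open set $O\subset\widetilde L$.

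Compare two different sequences of moves, the first at stage $n$ and the second at stage $n'$. Their points $\eta_+$ are different. The backward endpoints lie in $J_n^-$ and $J_{n'}^-$, and we can put these arcs in either order by taking $n\ll n'$ or $n\gg n'$. For one of these choices, both geodesics of the first pair lie on one side of both geodesics of the second, and are coherent with them. By Lemma \ref{disjoint}(3), the boundary curves are ordered in the same way. In the limit, the two sets $O$ are disjoint.

Hence $O$ is nonempty for at most countably many sequences of moves. The same argument, with the arcs $J_n^+$, applies to $g_2$. There are uncountably many sequences, so one of them satisfies (3).
\end{proof}

By (1) and (2), the geodesics $g_1$ and $g_2$ have trivial stabilizers, and neither is a translate of the other or of its reverse. Being limits of disjoint simple geodesics, they project to disjoint simple geodesics in $\Sigma$.

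\subsection{A collection of symplectic cylinders and Lagrangian ribbons.}

Cutting the one-holed torus bounded by $K_n'$ along $K_n$ gives a pair of pants.

\begin{proposition}\label{complex}
For large $n$, there are disjoint embedded arcs $I_1,I_2$ in this pair of pants, which join $K_n'$ to the two sides of $K_n$ and are orthogonal to both geodesics, with the following property. Let $\Lambda_i\subset Y$ be the conormal lift of $I_i$ which starts on $\dot K_n'$. Then $L$ is standard off a domain $Z$ which is disjoint from $T^*K_n$, from $T^*K_n'$, and from the cones over $\Lambda_1$ and $\Lambda_2$.
\end{proposition}

\begin{proof}
The manifold $W=X\smallsetminus L$ has two ends, both modeled on $(\RR\times Y,d(e^s\alpha))$. We give it a metric which is the same product metric on both ends. By Lemma \ref{disjoint}, the four half-cylinders give disjoint embedded symplectic cylinders in $W$.

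\medskip
\noindent\emph{Step 1: Make the cylinders standard at both ends.}
\medskip

At the upper end, the cylinders converge exponentially to the cones over the tangent lifts of the geodesics. At the lower end, they converge exponentially to the cones over the tangent lifts of their boundary curves. These four transverse knots are disjoint and embedded by Lemma \ref{disjoint}(3). Cut off the cylinders far out, so that they are conical at both ends.

Nearby strands of $K_n\cup K_n'$ are almost parallel. So a partition of unity gives a line field, almost orthogonal to these geodesics, on a neighborhood of them. The size of the neighborhood and the derivatives of the line field are controlled in terms of $\Sigma$ alone. As $\epsilon$ is small, we can slide each boundary curve to its geodesic along the integral curves, each point moving at constant speed. Strands running in the same direction keep their order, by Lemma \ref{disjoint}(3). Strands running in opposite directions have distant tangent lifts. Thus the tangent lifts undergo a transverse isotopy. Its trace is symplectic if it is run slowly enough in $s$, at a rate independent of $n$. Insert this trace in the lower end. Each cylinder now agrees at both ends with the cone over the tangent lift of its geodesic.

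\medskip
\noindent\emph{Step 2: Construct the ribbons.}
\medskip

Choose an embedded path in the smooth part of $C_i$ which runs from $\widetilde L$ to infinity and lies in $\{\tau=0\}$ near its ends. By Proposition \ref{special}(3), (R3) and Proposition \ref{ends}, two sheets converge smoothly to $C_i$ along this path, uniformly up to both ends. By Proposition \ref{special}(2), Lemma \ref{leaf} and the bound on $|r|$, all other sheets stay a definite distance from the path in $\widetilde W$. Step 1 preserves both the closeness of the two sheets and their distance from the others. Indeed, the separation of two strands along an integral curve is interpolated linearly.

So, for each $i$, we have two strips $\RR\times(-\delta,\delta)$ in $W$. The first lies in the cylinder over $K_n'$, and the second in the cylinder over $K_n$ or $\bar K_n$. They are uniformly symplectic, and they are isolated from the rest of the configuration. The second is the normal graph over the first of a nowhere zero section $u_n$, and $u_n\to0$ in $C^1$.

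The graphs of $tu_n$, $0\le t\le1$, foliate an embedded hypersurface by symplectic strips. Its characteristics are transverse to the strips, and cross from $t=0$ to $t=1$ within a distance $O(\sup|u_n|)$. Let $\ell_i$ be a path along the middle of the first strip, with $\tau=0$ near both ends. The characteristics through $\ell_i$ form an embedded Lagrangian ribbon $\mathcal R_i$. It meets the cylinders only along its two edges, and its characteristics are $\omega$-orthogonal to them there.

At both ends, $\mathcal R_i$ is the cone over the same short Legendrian arc $\Lambda_i$. For disjoint hyperbolic geodesics, the difference of their directions is bounded by a multiple of their distance. So $\Lambda_i$ is nowhere vertical, and it is the conormal lift of an embedded arc $I_i$ between the two strands. Along $I_1$ the curve $K_n'$ is parallel to $K_n$, and along $I_2$ it is parallel to $\bar K_n$. Hence the two arcs end on different sides of $K_n$, and they cut the pair of pants into an octagon $\mathcal O$.

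A small sideways detour of $\ell_i$, high in the upper end, changes $\int_{\ell_i}\lambda'$ by any desired amount. We make this integral vanish. By Stokes' theorem it then vanishes on the other edge of $\mathcal R_i$ too.

\medskip
\noindent\emph{Step 3: Compare the framings.}
\medskip

The application of $(*)$ in the proof of Lemma \ref{disjoint}(1) shows that, on each cylinder, the field $\nu$ extends from the ends to a nowhere zero normal field. Along an edge of a ribbon, the characteristic direction has a winding number relative to $\nu$. Twisting the extension adds the same integer to all winding numbers on a cylinder. So we can make them all zero, provided that the two numbers $m_1,m_2$ on the cylinder over $K_n'$ are equal.

To see that they are, lift $\mathcal O$ to $\widetilde L$. Its sides determine four ribbons and four strips in the lifted cylinders. These form an annulus $\mathcal V\subset\widetilde W$ which is standard at both ends. Let $C$ be the lifted cylinder which contains one of the two strips belonging to $K_n'$, and let $C^\nu$ be its push-off along $\nu$. We choose $\nu$ to point away from $\mathcal O$ at the ends. The surface $C^\nu$ meets $\mathcal V$ only near the two edges in $C$, and $C^\nu\bullet\mathcal V=\pm(m_1-m_2)$. Attach the lifted octagon to $\mathcal V$, and attach to $C^\nu$ the half of $\widetilde L$ which does not contain the octagon. This adds no intersections, so $m_1=m_2$ by $(*)$.

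\medskip
\noindent\emph{Step 4: Apply the neighborhood theorems.}
\medskip

The edges divide the cylinders into pieces. Since $\lambda'$ has integral zero along each edge, every piece, truncated at both ends, has the same area as the corresponding piece of the cone. So there are area preserving parametrizations of the cylinders by the cones, which are the identity near the ends and match the edges. By Step 3 and the symplectic neighborhood theorem, they extend to symplectic embeddings of neighborhoods, equal to the identity near the ends, which take the cones over the $\Lambda_i$ to Lagrangians tangent to the $\mathcal R_i$ along the edges.

Near an edge, choose coordinates in which the cylinder is $\{q_2=p_2=0\}$ and one of these two Lagrangians lies in $\{q_1=p_2=0\}$. The other is generated by a function of $(p_1,q_2)$ of size $O(q_2^3)$. The Hamiltonian flow of this function, suitably cut off, identifies the two and fixes the cylinder. Weinstein's theorem now extends the embedding along the ribbons. Together with $\Psi_0$ near the zero section and the identity near infinity, this gives the required map $\Psi$.
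\end{proof}

\subsection{Proof of Proposition \ref{A}.}

Take $Z$ from Proposition \ref{complex}. Choose collars of $K_n$ and $K_n'$ as in Example \ref{inflate}, in which the arcs $I_i$ have the form $\{q_1=\text{const}\}$.

We draw a closed front in $\mathcal O$. Push the four sides which come from $I_1$ and $I_2$ slightly into $\mathcal O$. We keep $q_1$ constant on them in the collars, and keep the cones over their conormal lifts disjoint from $Z$. Two of these arcs approach each of the other four sides of $\mathcal O$. Inside $\{|q_2|<\delta/2\}$, bend these two toward each other and join them in a cusp pointing toward the geodesic, keeping them transverse to the curves $\{q_2=\text{const}\}$. The coorientations match at the cusps, because both $\Lambda_i$ start on $\dot K_n'$. We obtain a Legendrian knot $\Lambda\subset Y$, whose front bounds a disk and has four outward cusps.

Over $\{|q_2|\le\delta/2\}$, the ratio $|p_2/p_1|$ is bounded on $\Lambda$. Over the rest of the collars, $p_2$ vanishes on $\Lambda$. So, after enough inflation along $T^*K_n$ and $T^*K_n'$, the domain $Z$ is disjoint from the cone over $\Lambda$.

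An isotopy of $\Sigma$ takes the front to a standard astroid in a Euclidean chart. This is the front with support function $\pm\cos2\theta$. Scaling the support function to zero gives a Legendrian isotopy from $\Lambda$ to the unit circle in a fiber $T_x^*\Sigma$. Extend it to a contact isotopy of $Y$, and lift this to $\RR\times Y$. The lift moves $Z$ off $T_x^*\Sigma$.

By Lemma \ref{move}, $L$ is Lagrangian isotopic to some $L'$ which is standard off a domain in $T^*U$, where $U$ is the complement of a small closed disk $D$ about $x$. By Lemma \ref{erase}(1), there is a compactly supported symplectomorphism $\phi$ of $T^*\Sigma$ which agrees with $\Psi$ outside a compact subset of $T^*U$. Then $\phi^{-1}(L')$ coincides with the zero section over $D$. Translating it along a closed one-form which vanishes on $D$, we make it exact. This is the required $L_1$. \qed

\subsection{Proof of Proposition \ref{B}.}

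Over a neighborhood of the given fiber, $L$ is a graph. After a Hamiltonian isotopy it coincides with the zero section over a disk. Let $S$ be the complement of a smaller closed disk. Give $S$ a complete hyperbolic metric with a funnel end, such that $L$ differs from the zero section only over the interior of the convex core $S_0$.

The projection $L\cap T^*S_0\to S_0$ is a map of degree one between surfaces of the same genus, and is the identity on the boundary. So it is homotopic to a diffeomorphism relative to the boundary. We may therefore choose all the data of Section \ref{stretch} to be standard over $S\smallsetminus S_0$, with the model structure at all heights there.

Choose disjoint properly embedded geodesics $\gamma_1,\dots,\gamma_j$ which cut $S$ into a disk. Their distinct lifts are a definite distance apart, and we take $\epsilon$ much smaller than this distance.

\begin{lemma}\label{arcs}
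After a small perturbation of the $\gamma_i$, the Lagrangian $L\cap T^*S$ is standard off a domain $Z$ which is disjoint from every $T^*\gamma_i$.
\end{lemma}

\begin{proof}
The surface $S$ covers the double of $S_0$. By (R4), for each $N$ the $N$-neighborhood of $S_0$ embeds isometrically in a closed hyperbolic surface $\Sigma_N$. Extend $L$ by the zero section to an exact Lagrangian in $T^*\Sigma_N$. The constants in Section \ref{estimates} depend only on the data over $S_0$, so one value of $T$ works for all $N$.

Closed orbits of the geodesic flow are dense. So we may perturb $\gamma_i$ until its part in this neighborhood lies on a closed geodesic of $\Sigma_N$. Lemma \ref{exist} then gives sheets over the lifts of $\gamma_i$ and $\bar\gamma_i$. They are embedded, and disjoint off $\widetilde L$, by Lemma \ref{disjoint}. Put the origin of $\tau$ over $S_0$.

Center the weight $\rho$ at $\tau=N/2$. Extend the form $\mu$ across the middle, by the same formula away from the lifts of $S_0$, and with bounded $C^1$-norm over them. This also defines $\cA$ at the middle heights. A sheet lies over a lift of $S_0$ only where $|\tau-N/2|\geq N/4$. Hence Lemma \ref{action}(1) holds across all heights, with an error which tends to zero as $N\to\infty$. Since $\cA\geq\cA_0$ in the bottom and $\cA\le\cA_0$ in the top, Lemma \ref{limit} applies at every height, with $m=1$. Thus, near $\tau=N/2$, the sheet is an arbitrarily small graph over $P_g$, uniformly in the height. The same is true near $\tau=-N/2$.

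Cut off these graphs, and continue by $P_g$ for $|\tau|\geq N/2+1$. The geodesics diverge in the funnel, so this creates no intersections. The resulting strips project to disjoint embedded symplectic surfaces in $T^*S\smallsetminus L$, which are standard outside a bounded range of $\tau$. Steps 1, 3 and 4 of the proof of Proposition \ref{complex} now apply relative to the standard region. There are no ribbons, and in Step 1 one simply scales the boundary graphs to zero.
\end{proof}

We move $Z$ three times, using Lemma \ref{move}.

\medskip
\noindent\emph{A translation.} Inflate along each $T^*\gamma_i$. Then translate the part of $Z$ over each collar along $d(Mq_1\chi_1(q_2))$, where $\chi_1$ is supported in $(-\delta/2,\delta/2)$ and equals $1$ on $[-\delta/4,\delta/4]$. Choose $M$ first, so large that $p_1$ becomes positive on $Z$ over $\{|q_2|\le\delta/4\}$. Then choose the inflation so large that $p_2$ does not vanish during the translation.

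The projection of $Z$ is contained in the union of a closed disk $\Delta$ and of rectangles $\{|q_1|\le N',\ |q_2|\le\delta/8\}$, which are attached to $\Delta$ along their sides $q_2=\pm\delta/8$. It meets $\partial\Delta$ only in these sides. On the rectangles, put
$$F=1+(\delta^2/64-q_2^2)\,e^{-q_1}.$$
There $dF\neq0$ and $\partial F/\partial q_1\le0$. Extend $F$ to a regular neighborhood $U_0$ of the union, so that $F=|x|^2$ near $\Delta$ in coordinates which identify $\Delta$ with the unit disk. The only critical point of $F$ is $x=0$. By construction, $Z$ misses the rays $\RR_{\geq0}\,dF$ over the complement of the interior of $\Delta$.

\medskip
\noindent\emph{A radial move.} Let $\chi_2(|x|)\geq0$ equal $1$ on $\Delta$ and be supported near it. The Hamiltonian flow of $-\chi_2(|x|)\,|p|$, with the Euclidean norm, preserves the complement of the zero section and moves outward radial covectors toward the center. Its time-one map takes the rays over $\partial\Delta$ to the rays of the central fiber. It takes the rays $\RR_{>0}\,dF$ over $U_0\smallsetminus\Delta$ onto those over $U=U_0\smallsetminus\{0\}$. After this move,
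$$Z\subset\Omega=T^*U\smallsetminus\RR_{\geq0}\,dF .$$

\medskip
\noindent\emph{A contraction.} For $0<t\le1$, the maps
$$\psi_t(p)=-dF+t\,(p+dF)$$
multiply $\omega$ by $t$ and send $\Omega$ into itself. So Lemma \ref{move} gives Lagrangians $L_t$ which are standard off $\psi_t(Z)$.

By Lemma \ref{erase}(1), the manifold obtained from $T^*U$ by replacing $Z$ is symplectomorphic to $T^*U$, by a map which is the identity outside a compact set $Z'$. Conjugating by $\psi_t$, we get a compactly supported symplectomorphism $\phi_t$ of $T^*S$ which agrees, outside $\psi_t(Z')$, with the map $\Psi$ for $L_t$. Since $dF$ has no zeros on $U$, the set $\psi_t(Z')$ misses the zero section for small $t$. Then $L_t=\phi_t(S)$.

By Lemma \ref{erase}(2), $\phi_t(S)$ is Lagrangian isotopic to $S$ with compact support. Hence $L$ is Lagrangian isotopic, and so Hamiltonian isotopic, to the zero section of $T^*\Sigma$. This completes the proofs of Proposition \ref{B} and of Theorem \ref{one}. \qed

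\section{Proof of Theorem \ref{two}.}

By Theorem \ref{one}, $L=\phi(\Sigma)$ for a compactly supported symplectomorphism $\phi$. Let $\widetilde\phi$ be the lift of $\phi$ to $T^*\HH^2$ which is the identity where $|p|$ is large. For a fiber $T_x^*\HH^2$, the Lagrangian plane $\widetilde\phi(T_x^*\HH^2)$ agrees with this fiber outside a compact set, and it meets $\widetilde L$ transversally in one point. By (R5), it is carried to the fiber by a Hamiltonian isotopy with compact support in $T^*D$, for some disk $D\subset\HH^2$ containing $x$.

By (R4), $D$ embeds in a finite cover $\Sigma'$ of $\Sigma$, and the isotopy descends to $T^*\Sigma'$. The preimage of $L$ in $T^*\Sigma'$ is closed, connected and exact. The isotopy takes it to a Lagrangian which meets a fiber transversally in one point. Proposition \ref{B}, applied to $\Sigma'$, finishes the proof. \qed

\end{document}
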